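\documentclass{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\rh}{\mathsf{h}}
\newcommand{\rc}{\mathsf{c}}
\newcommand{\rH}{\mathsf{H}}
\newcommand{\rC}{\mathsf{C}}
\newcommand{\rF}{\mathsf{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ed}{\operatorname{ed}}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rk}[Thm]{Remark}

\begin{document}
\title{\textsc{Flip dynamics on critical Fortuin--Kasteleyn planar maps mix in polynomial time}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
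We study the Markov chain on Fortuin--Kasteleyn planar maps with $n$ edges which, at each step, either rotates an edge or switches its state. We prove that at the self-dual point, for every cluster weight $q>0$, its mixing time from the worst initial state is polynomial in $n$, with an exponent that does not depend on $q$. This extends the polynomial bounds of Caraceni and Stauffer \cite{CS20,Car20} from uniform maps to maps coupled to critical matter. The result includes the range $q>4$, in which critical dynamics on a fixed torus are exponentially slow, and it carries over to Ising and Potts maps with Swendsen--Wang updates. The proof has two parts. First, we use a cyclic version of Sheffield's hamburger-cheeseburger encoding to identify the state space, up to polynomial distortion, with the boundary of a subset of a hypercube whose fibres are monotone. Secondly, we show that every such boundary satisfies a polynomial Poincar\'e inequality, provided that the fibres have density one half.
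\end{abstract}

\tableofcontents

\section{Introduction}

Random planar maps weighted by a critical model of statistical mechanics are the standard discretisation of two-dimensional quantum gravity coupled to matter. Since the 1980s they have been simulated by Markov chains which alternate local changes of the map, called flips, with updates of the matter field; see \cite{KKM85}, and \cite{BJ92} for Potts models. These chains have long autocorrelation times in practice \cite{ABJ94}, and a basic question is whether they reach equilibrium in a time which is polynomial in the size of the map. We answer this question for the critical Fortuin--Kasteleyn (FK) model.

A \textbf{decorated map} is a pair $x=(\mathfrak m,\omega)$, where $\mathfrak m$ is a planar map and $\omega$ is a set of edges of $\mathfrak m$, called open. Let $\X_n$ be the set of decorated maps with $n$ edges. Write $\ell(x)$ for the number of loops separating the open clusters of $x$ from the dual clusters, and $r(x)\in\{1,\dots,2n\}$ for the number of distinct ways of rooting $x$ at a half-edge. For $q>0$, the \textbf{self-dual} FK$(q)$ planar map, with its root forgotten, has law
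\begin{equation}\label{eq:law}
\pi(x)=\frac{r(x)\,w(x)}{Z},\qquad w(x)=q^{\ell(x)/2},\qquad x\in\X_n .
\end{equation}
Given $\mathfrak m$, the set $\omega$ follows the random-cluster measure with parameters $q$ and $p_0=\sqrt q/(1+\sqrt q)$. The map $\mathfrak m$ is uniform when $q=1$, and is weighted by the Ising partition function when $q=2$. The large-scale geometry depends strongly on $q$: recent preprints identify the scaling limit as a Liouville quantum gravity sphere for $q<4$ \cite{OAI26a} and as the continuum random tree for $q>4$ \cite{OAI26b}.

The \textbf{flip dynamics} is the following Metropolis chain on $\X_n$. From the state $x$, choose a half-edge uniformly at random. With equal probabilities, propose to slide it one step forwards along a face, to slide it one step backwards, or to switch the state of its edge. If $y$ is the result, accept it with probability $\frac12\min(1,w(y)/w(x))$. The two slides are the edge rotations of \cite{Car20}, which correspond to edge flips of the associated quadrangulation; they are defined precisely in Section~\ref{sec:dynamics}. The chain is reversible with respect to $\pi$. We write $t_{\rm rel}$ for the inverse of its spectral gap, and $t_{\rm mix}$ for its total variation mixing time from the worst initial state.

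Two special situations have been studied before. In the first there is no matter. Budzinski \cite{Bud17} showed that flips on uniform triangulations of the sphere need at least order $n^{5/4}$ steps to mix. Caraceni and Stauffer \cite{CS20} bounded the relaxation time of flips on uniform quadrangulations by $O(n^{11/2})$, and Caraceni \cite{Car20} obtained the same bound for edge rotations on uniform maps, which is essentially the case $q=1$ above. These upper bounds are the closest earlier results to ours. They rest on a way of growing a uniform object one piece at a time, and we know of no such scheme for $q\ne1$.

In the second situation the graph is fixed. On the square lattice with $q\ge1$, single-edge dynamics mix rapidly away from the critical point \cite{BS17}. At the critical point on the torus, Gheissari and Lubetzky proved a quasi-polynomial upper bound for $1<q\le4$ \cite{GL20}, and a lower bound exponential in the side length for $q>4$ \cite{GL18}. For $q=2$, Guo and Jerrum \cite{GJ18} proved polynomial mixing on every graph. Even this last result does not control the flip dynamics, since the map itself must equilibrate under a weight which depends on the whole of it.

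Our main result covers all values of $q$ at once.

\begin{Thm}[Polynomial mixing of the flip dynamics]\label{thm:main}
There is an absolute constant $C$ such that, for all $q>0$ and $n\ge2$, the flip dynamics on self-dual $\mathrm{FK}(q)$ planar maps with $n$ edges satisfies
\[
\max(t_{\rm rel},t_{\rm mix})\le\big((q+q^{-1})\,n\big)^{C}.
\]
\end{Thm}

\noindent As far as we know, no subexponential bound was previously available for any $q\neq1$. The theorem shows in particular that the exponential slowdown for $q>4$ disappears when the lattice is allowed to fluctuate. Simulations of Potts models often use cluster updates for the matter field, and these are covered as well.

\begin{Cor}[Ising and Potts maps with cluster updates]\label{cor:SW}
Let $q\ge2$ be an integer. The conclusion of Theorem~\ref{thm:main} also holds for the chain in which each proposed switch is replaced by a Swendsen--Wang update of $\omega$ on the current map.
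\end{Cor}

Our second result is the analytic input of the proof, and does not involve maps. Ding and Mossel \cite{DM14} showed that the random walk confined to a large increasing subset of the hypercube mixes rapidly. We need the corresponding statement for the \emph{boundary} of such a set. For $A\subset\{0,1\}^N$, let $\partial A$ be the set of points of $A$ which have a neighbour outside $A$, and let $|z-z'|$ denote the Hamming distance.

\begin{Thm}[Expansion of monotone boundaries]\label{thm:boundary}
There is an absolute constant $C$ such that, for every increasing set $A\subset\{0,1\}^N$ of density $1/2$ and every $g:\partial A\to\mathbb R$,
\[
\min_{c\in\mathbb R}\sum_{z\in\partial A}(g(z)-c)^2\le(2N)^C\sum_{\substack{z,z'\in\partial A\\|z-z'|\le2}}(g(z)-g(z'))^2 .
\]
\end{Thm}

Let us describe the strategy. Sheffield's bijection \cite{She16} encodes an FK map by a word with independent letters, conditioned so that an associated walk stays in a quadrant and returns to the origin. This conditioning is the first obstacle. The second is that changing one letter can alter the map in many places. We remove the quadrant condition by reading words around a circle. This costs only a polynomial factor, because the two sides of a loop are encoded by separate sequences of blocks which can be shifted independently. The block decomposition is due to Berestycki, Laslier and Ray \cite{BLR17}, and we use a form of its geometric description by Berestycki and Da Silva \cite{BDS25}. After this step one constraint remains: an integer, the discrepancy of the word, must vanish. The discrepancy is not additive, but it is monotone in the types of the letters, and self-duality makes it odd. Its zero set is therefore essentially the boundary of a monotone set of density $1/2$. We deal with the second obstacle by moving the effect of a changed letter through the word one position at a time.

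We have not tried to compute the exponent $C$, and the value given by the proof is certainly far from optimal. We also obtain nothing away from the self-dual point; see Remark~\ref{rk:selfdual}.

\medskip
Section~\ref{sec:prelim} defines the dynamics and recalls the encoding by words. In Section~\ref{sec:words} we introduce closed words and compare changes of letters with flips. Section~\ref{sec:boundary} proves a fibred version of Theorem~\ref{thm:boundary}, and can be read independently. The two parts are combined in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

Except in Section~\ref{sec:boundary}, we write $a\lesssim b$ if $a\le((q+q^{-1})n)^Cb$ for an absolute constant $C$. Constants implicit in $O(\cdot)$ are also absolute.

\subsection{Decorated maps and the flip dynamics}\label{sec:dynamics}

\paragraph{Maps and loops.}
We describe a map with $k\ge1$ edges by its $2k$ half-edges, the involution $a\mapsto\bar a$ exchanging the two halves of each edge, and the permutation $\nu$ sending a half-edge to the next one counterclockwise around its vertex. A half-edge is open or closed according to the state of its edge. Set
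\begin{equation}\label{eq:sigma}
\sigma(a)=\begin{cases}\nu(\bar a)&\text{if $a$ is open},\\ \nu(a)&\text{if $a$ is closed}.\end{cases}
\end{equation}
Iterating $\sigma$ amounts to walking along the boundary of an open cluster, so the loops of $x$ are the cycles of $\sigma$. Note that the involution, the states and $\sigma$ together determine $x$.

We call $y$ a \textbf{minor} of $x$ if it is obtained by deleting one edge which is not a bridge, or by contracting one edge which is not a self-loop. Switching an edge multiplies $\sigma$ by a transposition, and so changes $\ell$ by one. Deleting a closed edge or contracting an open one, in the above sense, leaves $\ell$ unchanged. Hence $|\ell(x)-\ell(y)|\le1$ when $y$ is a minor of $x$. A decorated map with $k$ edges has at most $2k$ minors. It is a minor of $O(k^2)$ decorated maps, since the new edge is specified by two corners and a bounded amount of further information.

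\paragraph{Rotations.}
Let $n\ge2$, let $a$ be a half-edge and put $b=\nu(a)$. The \textbf{rotation} $R_a$ removes $a$ from its cycle of $\nu$ and puts it back as follows:
\begin{itemize}
\item if $b\notin\{a,\bar a\}$, then $a$ is inserted just after $\bar b$, so that it slides along the edge of $b$;
\item if $b=\bar a$, then $a$ becomes a new vertex of degree one;
\item if $b=a$, then $a$ is inserted just after $\bar a$.
\end{itemize}
The second case turns an empty self-loop into a pendant edge, and the third turns a pendant edge into an empty self-loop. All edges keep their states, and the map remains connected and planar. When the positions of the other half-edges are fixed, $R_a$ permutes the possible positions of $a$, so it is invertible. A \textbf{move} is one of $R_a$, $R_a^{-1}$, or the switch of an edge. These are the three proposals of the flip dynamics.

On maps with labelled half-edges the proposals are symmetric, so the chain is reversible with respect to $w$. It commutes with relabelling, and the number of labellings of $x$ is proportional to $r(x)$. The chain on $\X_n$ is thus reversible with respect to \eqref{eq:law}.

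\paragraph{The inequality to be proved.}
Write $x\sim y$ if $x$ and $y$ differ by a move, and for $f:\X_n\to\mathbb R$ set
\[
\En(f)=\sum_{x\sim y}\min(w(x),w(y))\,(f(x)-f(y))^2 .
\]
If $x\sim y$, the transition matrix $P$ satisfies $\pi(x)P(x,y)\ge\min(w(x),w(y))/(12nZ)$. Since also $\pi\le2nw/Z$, the bound $t_{\rm rel}\lesssim1$ will follow once we show that, for all $f$,
\begin{equation}\label{eq:goal}
\min_{c\in\mathbb R}\sum_{x\in\X_n}w(x)(f(x)-c)^2\lesssim\En(f).
\end{equation}

\subsection{Relocating a bounded number of edges}

For $y\in\X_{n-1}$, let $\Ext(y)\subset\X_n$ be the set of decorated maps of which $y$ is a minor.

\begin{Lem}[Relocating one edge]\label{lem:oneedge}
Any two elements of $\Ext(y)$ are joined by a sequence of moves within $\Ext(y)$.
\end{Lem}

\begin{proof}
Let $x\in\Ext(y)$ and let $e=\{a,\bar a\}$ be the extra edge. We first make $e$ pendant. If $y$ is obtained by deleting $e$, then $a$ and $\bar a$ sit in corners of the same face of $y$. Repeated applications of $R_a$ carry $a$ around this face until it lies just before $\bar a$, and one more makes it a vertex of degree one. If $y$ is obtained by contracting $e$, then, as long as $a$ is not alone at its vertex, we apply $R_b$ with $b=\nu^{-1}(a)$. This moves $b$ to just after $\bar a$ and does not change the contracted map.

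Now $a$ is alone at its vertex and $\bar a$ sits in a corner of $y$. The rotation $R_{\bar a}$ takes $e$ to the next corner of the same face. With $b=\nu^{-1}(\bar a)$, two applications of $R_b$ take $e$ to the previous corner of the same vertex. Throughout these operations, contracting $e$ gives $y$. As $y$ is connected, $e$ can reach every corner. Finally, its state can be switched.
\end{proof}

Let $\dist$ be the graph distance on $\X_n$ for which two decorated maps are adjacent when they have a common minor.

\begin{Cor}\label{cor:relocate}
For every fixed $r$, with an implicit exponent depending only on $r$,
\[
\sum_{\dist(x,x')\le r}w(x)(f(x)-f(x'))^2\lesssim\En(f).
\]
\end{Cor}

\begin{proof}
Balls of radius $r$ have $n^{O(r)}$ elements, and $\ell$ varies by $O(r)$ on each of them. By Lemma~\ref{lem:oneedge} and the bound $|\Ext(y)|=O(n^2)$, each pair $(x,x')$ in the sum is joined by $O(rn^2)$ moves within distance $r$ of $x$. Apply the Cauchy--Schwarz inequality along these paths. The weights along a path are comparable to $w(x)$, and each move is used by $n^{O(r)}$ pairs.
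\end{proof}

\subsection{Chord diagrams and the hamburger-cheeseburger bijection}

\paragraph{From diagrams to decorated maps.}
A \textbf{diagram} $D$ consists of $2k$ points on an oriented circle, paired by $k$ chords. Each chord has a type, $\rh$ or $\rc$, and may be marked. We require that chords of the same type do not cross, and that marked chords do not cross. Let $\bar a$ be the point paired with $a$, let $s(a)$ be the point following $a$ on the circle, and put
\[
\nu(a)=s(\bar a)\ \text{ if $a$ has type }\rh,\qquad \nu(a)=s(a)\ \text{ if $a$ has type }\rc .
\]
This is Mullin's construction \cite{Mul67,Ber08}. It gives a planar map in which the chords of type $\rh$ form a spanning tree, and $s$ lists the half-edges in the order of the contour of this tree. We declare open the unmarked chords of type $\rh$ and the marked chords of type $\rc$, and call the resulting decorated map $x(D)$. Erasing a chord contracts an edge of the tree or deletes an edge outside the tree, so it produces a minor. By \eqref{eq:sigma},
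\begin{equation}\label{eq:sigmaD}
\sigma(a)=s(a)\ \text{ if $a$ is unmarked},\qquad\sigma(a)=s(\bar a)\ \text{ if $a$ is marked}.
\end{equation}
There is one cycle of $\sigma$ for each region into which the marked chords cut the disc. Therefore
\begin{equation}\label{eq:loops}
\ell(x(D))=1+\#\{\text{marked chords of }D\}.
\end{equation}

\begin{Lem}\label{lem:diagrams}
If two diagrams $D,D'$ with $n$ chords become equal after $r$ chords are erased from each, then $\dist(x(D),x(D'))\le2r$.
\end{Lem}

\begin{proof}
Draw both on one circle so that the common chords coincide, and choose an interval of the circle containing none of their points. In either diagram, replace the $r$ other chords, one at a time, by unmarked chords of type $\rh$ placed side by side in this interval. Each replacement moves the decorated map by distance at most one, and the final diagram is the same in both cases.
\end{proof}

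\paragraph{From words to diagrams.}
We consider words in the \textbf{burgers} $\rh,\rc$ and the \textbf{orders} $\rH,\rC,\rF$. The order $\rH$ \emph{accepts} $\rh$, the order $\rC$ accepts $\rc$, and $\rF$ accepts both. A word is read from left to right while maintaining a \textbf{stack}, which is a set of burgers identified with their positions. Each burger is added to the stack. Each order removes the most recent burger of the stack that it accepts; if there is none, the order is \emph{unserved}. The burgers remaining at the end are \emph{leftover}.

Unless stated otherwise the initial stack is empty. A nonempty initial stack is regarded as lying to the left of the word. Its burgers are older than all the others, so they are taken only by orders which would otherwise be unserved, and the rest of the pairing is unaffected.

A word is \textbf{complete} if it has no unserved order and no leftover burger. We then place its letters around a circle, join each burger to its order by a chord of the type of the burger, and mark the chords which end at an $\rF$. This gives a diagram $D(W)$, and we write $x(W)=x(D(W))$.

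\begin{Thm}[{Sheffield \cite[Section 4.1]{She16}; see also \cite{Ber08}}]\label{thm:sheffield}
The map sending $W$ to $x(W)$, rooted at the first letter, is a bijection between complete words of length $2k$ and rooted decorated maps with $k$ edges.
\end{Thm}

In particular, Lemma~\ref{lem:diagrams} shows that $\X_n$ has diameter at most $2n$ for $\dist$. Hence Corollary~\ref{cor:relocate} implies \eqref{eq:goal} for bounded $n$. \emph{From now on we assume that $n$ exceeds a large absolute constant.}

\section{Closed words and decorated maps}\label{sec:words}

In this section we enlarge the set of complete words, and show that it still encodes decorated maps with polynomial multiplicity. We then prove that changing a bounded number of letters can be simulated by moves at polynomial cost.

\subsection{Closed words as diagrams}

A word is \textbf{closed} if every $\rF$ is served, the number of leftover $\rh$ equals the number of unserved $\rH$, and the number of leftover $\rc$ equals the number of unserved $\rC$.

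Let the letters of a closed word $W$ occupy some or all of the positions $1,\dots,N$, and repeat them with period $N$ along $\mathbb Z$. Let $B$ be the set of leftover burgers. If we read $W$ from the initial stack $S_0=B-N$, then every order is served, the initial stack is used up, and the final stack is $B$. The reading therefore extends periodically to $\mathbb Z$. Let $S_u$ be the stack after position $u$. When the order at $j$ takes the burger at $i$ we call $(i,j)$ an \textbf{arc}, and we say that it \emph{covers} $u$ if $i\le u<j$. The arcs have the following properties.
\begin{enumerate}
\item[(A1)] They form an $N$-periodic perfect matching of the letters, in which each burger is paired with a later order accepting it.
\item[(A2)] There are no arcs $(i,j)$, $(i',j')$ with $i<i'<j<j'$ such that $j$ accepts $i'$.
\item[(A3)] No arc ending at an $\rF$ covers $0$.
\end{enumerate}
Applying (A2) to an arc and its translate shows that all arcs have length less than $N$. Two chords obtained by reducing arcs modulo $N$ can therefore cross only if they have lifts with $i<i'<j<j'$. By (A2), this is impossible if they have the same type or if both end at an $\rF$. So the arcs define a diagram $D(W)$ and a decorated map $x(W)$, which agree with the earlier ones when $W$ is complete.

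\begin{Lem}[Characterisation of closed words]\label{lem:arcs}
If a word admits a system of arcs satisfying \textup{(A1)--(A3)}, then it is closed and these are its arcs.
\end{Lem}

\begin{proof}
Define $S_u$ as the set of burgers whose arcs cover $u$. By (A2), the order at $j$ is paired with the most recent burger of $S_{j-1}$ that it accepts. The arcs thus describe the reading from the initial stack $S_0$. From the empty stack, the unserved orders are those whose arcs cover $0$, and none is an $\rF$ by (A3). The leftover burgers are those whose arcs cover $N$. By periodicity, their numbers agree for each type.
\end{proof}

\subsection{Counting the closed words of a given map}

The next proof uses the decomposition of a word into maximal excursions \cite{BLR17}. For its relation to a loop and the cluster on either side of it, in the infinite map, see \cite[Section 3.1]{BDS25}. We derive the finite version that we need from \eqref{eq:sigmaD}.

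\begin{Prop}[Polynomial multiplicity]\label{prop:mult}
For every $x\in\X_k$, there are at most $(2k)^3$ closed words $W$ with $x(W)=x$.
\end{Prop}

\begin{proof}
An \emph{excursion} of $W$ is an interval running from a burger to an $\rF$ which takes it. By (A2) and (A3), excursions are nested or disjoint and do not wrap around. Cut $W$ into \emph{blocks}, namely the maximal excursions and the remaining single letters. A letter is \emph{exposed} if it is not paired within its block.

Consider an excursion starting with $\rc$. By (A2), all its burgers are paired inside it, and so are all its orders which accept $\rc$. Only letters $\rH$ can be paired outside. We call \emph{$\rh$-blocks} the single letters $\rh$ and $\rH$ and the maximal excursions starting with $\rc$, and define $\rc$-blocks symmetrically. An $\rh$-block exposes either one $\rh$ or some number of $\rH$. By (A2), these exposed letters are paired as opening and closing brackets in their periodic sequence.

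\medskip\noindent\textbf{Claim 1:} \emph{One can shift the sequence of $\rh$-blocks cyclically by some amount $r$, and the sequence of $\rc$-blocks by some amount $r'$, keeping the pattern in which the two kinds alternate, so as to obtain a complete word $W^*$ with the same blocks and the same pairs.}

Consider the number of exposed $\rh$ minus the number of exposed $\rH$ read so far. It ends at zero, and does not increase inside an excursion, so it attains its minimum at a boundary between blocks. Starting the sequence of $\rh$-blocks there makes its exposed letters well bracketed. Do the same for the $\rc$-blocks. In the resulting word, the pairs inside a block are unchanged, as they do not depend on the stack preceding it. The exposed letters of each type are paired as brackets, and a cyclic shift does not alter this pairing.

\medskip\noindent\textbf{Claim 2:} \emph{The rooted decorated map of $W^*$ is determined by that of $W$ and by $(r,r')$.}

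By \eqref{eq:sigmaD}, $\sigma$ sends the first letter of each block to the first letter of the next block. It permutes the other letters of each block among themselves, in a way which depends only on the block. Thus the loop through the root consists of the first letters of the blocks, in order. Such a letter is open exactly when its block is an $\rh$-block: it is then unmarked of type $\rh$, or marked of type $\rc$. To pass from $x(W)$ to $x(W^*)$, we therefore list this cycle of $\sigma$ from the root, shift its open entries by $r$ and its closed entries by $r'$, and root at the new first entry. The other cycles, the involution and the states are unchanged.

\medskip
There are at most $2k$ choices for each of the root of $x$, $r$ and $r'$. By Claim 2 and Theorem~\ref{thm:sheffield} they determine $W^*$, and undoing the shifts recovers $W$.
\end{proof}

\subsection{Interpolating between nearby closed words}

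Let $\ed(W,W')$ be the least number of insertions and deletions of letters needed to turn $W$ into $W'$. If $\ed(W,W')\le K$, we regard $W$ and $W'$ as subwords of a common word $Y$, all but at most $K$ of whose letters belong to both. Their stacks are then subsets of a common set. The following stability property is a form of an observation in \cite{She16}.

\begin{Lem}[Stability of the stack]\label{lem:stable}
Read $W$ and $W'$ as above from initial stacks $S_0,S_0'$ contained in a common ordered set of burgers. Then $|S_u\triangle S'_u|\le|S_0\triangle S'_0|+K$ at every position $u$ of $Y$.
\end{Lem}

\begin{proof}
A letter belonging to only one word changes the size of the symmetric difference by at most one, and a common burger does not change it. Suppose that a common order acts differently on the two stacks, and let $b$ be the most recent of the one or two burgers that it removes. Then $b$ is absent from the other stack, since otherwise the order would have taken it there too. Removing $b$ decreases the symmetric difference by one, and the other removal increases it by at most one.
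\end{proof}

Although the stacks stay close, the two diagrams can differ in many chords. We pass from one to the other in small steps, without ever moving far from $W$ as a word.

\begin{Prop}[Interpolation]\label{prop:interp}
Let $W,W'$ be closed, with $K$ and $Y$ as above, and let $N$ be the length of $Y$. There are closed subwords $V_0,\dots,V_N$ of $Y$, each omitting at most $11K$ letters, such that any two consecutive words in the list $W,V_0,\dots,V_N,W'$ have the same arcs, with at most $8K+2$ exceptions per period.
\end{Prop}

\begin{proof}
Extend both words with period $N$. Lemma~\ref{lem:stable}, applied from empty stacks, shows that their sets of leftover burgers differ in at most $K$ elements. Applying it again, the periodic stacks satisfy
\begin{equation}\label{eq:2K}
|S_u\triangle S'_u|\le2K,\qquad u\in\mathbb Z .
\end{equation}

Fix $0\le t\le N$. Take the arcs of $W'$ whose orders lie in $(0,t]+N\mathbb Z$, together with the arcs of $W$ whose orders lie in $(t,N]+N\mathbb Z$. Call the elements of $\{0,t\}+N\mathbb Z$ \emph{junctions}. Discard every arc $(i,j)$ which covers a junction $u$ with $i\notin S_u\cap S'_u$. By \eqref{eq:2K}, at most $4K$ arcs per period are discarded.

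The remaining arcs have distinct orders. We claim that no two of them, $(i,j)$ and $(i',j')$, satisfy
\[
i\le i'<j<j'\quad\text{with $j$ accepting $i'$}.
\]
If they come from the same word, this follows from (A1) and (A2). Otherwise there is a junction $u$ with $j\le u<j'$. The second arc covers $u$ and was kept, so $i'\in S_u\cap S'_u$. In the word which supplies $(i,j)$, the burger $i'$ is therefore in the stack both just before and just after position $j$. This is impossible: the order $j$ accepts $i'$, yet it takes $i$, which is either $i'$ itself or an older burger.

The case $i=i'$ of the claim shows that the remaining arcs have distinct burgers, and the case $i<i'$ is (A2). Property (A3) is inherited from $W$ and $W'$. By Lemma~\ref{lem:arcs}, their endpoints form a closed word $V_t$ with exactly these arcs.

The word $V_t$ omits at most $K+4K$ orders of $Y$. It has as many burgers as orders, while in $Y$ these numbers differ by at most $K$. So it omits at most $6K$ burgers. Finally, before any arc is discarded, the system for $t=0$ is that of $W$, the system for $t=N$ is that of $W'$, and the systems for $t$ and $t+1$ differ in at most two arcs per period. Discarding adds at most $8K$ exceptions.
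\end{proof}

\subsection{The discrepancy and comparison with the flip dynamics}

Let $\W$ be the set of words with $n$ burgers and $n$ orders in which every prefix contains at least as many burgers as orders. In such a word the stack is nonempty before each order, so every $\rF$ is served. Define the \textbf{discrepancy}
\begin{equation}\label{eq:d}
d(W)=\#\{\text{leftover }\rh\}-\#\{\text{unserved }\rH\}
=\#\{\text{unserved }\rC\}-\#\{\text{leftover }\rc\}.
\end{equation}
The two expressions agree because there are as many burgers as orders. A word of $\W$ is closed if and only if $d(W)=0$.

\begin{Lem}[Properties of the discrepancy]\label{lem:disc}
On $\W$, the following hold.
\begin{enumerate}
\item[(i)] Exchanging $\rh$ with $\rc$ and $\rH$ with $\rC$ throughout a word changes the sign of $d$.
\item[(ii)] $|d(W)-d(W')|\le\ed(W,W')$.
\item[(iii)] Replacing a letter $\rc$ by $\rh$, or a letter $\rH$ by $\rC$, does not decrease $d$.
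\end{enumerate}
\end{Lem}

\begin{proof}
Item (i) follows from \eqref{eq:d}. For the rest, read all words from a fixed initial stack with $n$ burgers of each type. Every order is then served, and the final stack contains $n+d(W)$ burgers $\rh$. Item (ii) now follows from Lemma~\ref{lem:stable}.

For (iii), describe a stack of size $m$ by its profile $(v(k))_{0\le k\le m}$, where $v(k)$ is the number of $\rh$ among its $k$ oldest burgers. The letters $\rc$ and $\rh$ extend the profile by $v(m+1)=v(m)$ and $v(m+1)=v(m)+1$ respectively. The orders $\rH$, $\rF$ and $\rC$ replace it by the profile whose value at $0\le k\le m-1$ is, respectively,
\[
\min\big(v(k),\,v(m)-1\big),\qquad v(k),\qquad\max\big(v(k),\,v(m)-(m-1-k)\big).
\]
Indeed, removing the most recent $\rh$ caps the profile at $v(m)-1$, and the last formula is the same statement for $k-v(k)$. All five operations are nondecreasing for the pointwise order. Moreover, the result of $\rc$ is below that of $\rh$, and the result of $\rH$ is below that of $\rC$. So the replacements in (iii) can only increase the final profile.
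\end{proof}

Let $\W_0=\{W\in\W:|d(W)|\le18\}$, and write $\#\rF(W)$ for the number of letters $\rF$ in $W$. The constants $18$ and $36$ below are those needed in Section~\ref{sec:proof}.

\begin{Prop}[From changes of letters to moves]\label{prop:compare}
There is a map $\Phi:\W_0\to\X_n$, with $\Phi(W)=x(W)$ for complete $W$, such that for all $f:\X_n\to\mathbb R$,
\begin{equation}\label{eq:compare}
\sum_{\substack{W,W'\in\W_0\\ \ed(W,W')\le36}}q^{\#\rF(W)/2}\big(f(\Phi(W))-f(\Phi(W'))\big)^2\lesssim\En(f).
\end{equation}
\end{Prop}

\begin{proof}
For a closed word $V$ of length $2k$, fix a diagram with $n$ chords obtained from $D(V)$ by erasing or adding $|k-n|$ chords, and let $\hat x(V)\in\X_n$ be its decorated map. For $W\in\W_0$ with $d(W)\ge0$, delete $d(W)$ leftover $\rh$ and $d(W)$ unserved $\rC$; if $d(W)<0$, proceed symmetrically. This does not affect the pairing of the other letters, and gives a closed word $W^\circ$. Set $\Phi(W)=\hat x(W^\circ)$.

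For each pair $(W,W')$ in \eqref{eq:compare} we have $\ed(W^\circ,W'^\circ)\le108$. Proposition~\ref{prop:interp} gives a list of $O(n)$ closed words from $W^\circ$ to $W'^\circ$. Each word $V$ of this list satisfies $\ed(V,W)=O(1)$, and is nonempty as $n$ is large. By \eqref{eq:loops},
\[
q^{\#\rF(W)/2}\lesssim w(\hat x(V)).
\]
By Lemma~\ref{lem:diagrams}, consecutive words $V,V'$ of the list satisfy $\dist(\hat x(V),\hat x(V'))\le r$ for an absolute constant $r$. The Cauchy--Schwarz inequality therefore bounds the left-hand side of \eqref{eq:compare}, up to a factor $\lesssim1$, by
\[
\sum_{\dist(x,x')\le r}J(x)\,w(x)(f(x)-f(x'))^2,
\]
where $J(x)$ counts the choices of $(W,W')$ and of an entry $V$ of its list with $\hat x(V)=x$.

Given $x$, the map $x(V)$ is obtained by $O(1)$ steps, each passing to a minor or reversing such a passage. This leaves $n^{O(1)}$ possibilities. Given $x(V)$, Proposition~\ref{prop:mult} leaves $n^{O(1)}$ possibilities for $V$. Given $V$, there are $n^{O(1)}$ possibilities for $W$ and $W'$, which are at bounded edit distance from it, and $O(n)$ for the index in the list. Hence $J(x)\lesssim1$, and Corollary~\ref{cor:relocate} completes the proof.
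\end{proof}

\section{A Poincar\'e inequality on the boundary of a monotone set}\label{sec:boundary}

Let $\Omega=\{0,1\}^M\times\{0,1\}^N$ and $L=M+N$. Let $\mu$ be a product measure on $\Omega$ under which the last $N$ bits are uniform, and each of the first $M$ bits takes either value with probability at least $\beta\in(0,1/2]$. In this section $\lesssim$ hides a factor $(L/\beta)^C$ with $C$ absolute. In particular, $\mu(z)\lesssim\mu(z')$ when $|z-z'|\le2$.

\begin{Thm}[Fibred version of Theorem~\ref{thm:boundary}]\label{thm:fibred}
Let $U\subset\Omega$, and suppose that for each $s\in\{0,1\}^M$ the fibre $U_s=\{\varepsilon:(s,\varepsilon)\in U\}$ is increasing and has density $1/2$. Then, for every $g:\partial U\to\mathbb R$,
\[
\min_{c\in\mathbb R}\sum_{z\in\partial U}\mu(z)(g(z)-c)^2\ \lesssim\ \mathcal D(g):=\sum_{\substack{z,z'\in\partial U\\|z-z'|\le2}}\mu(z)(g(z)-g(z'))^2 .
\]
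\end{Thm}

Here $\partial U$ is taken with respect to all $L$ coordinates. Theorem~\ref{thm:boundary} is the case $M=0$, $\beta=1/2$.

The qualitative principle is classical. If a set and its complement are connected, in a graph whose cycle space is generated by short cycles, then the boundary of the set is connected by short steps; see \cite{Tim13}. We make both hypotheses quantitative. We then view $g$ as the jump across $\partial U$ of a function which is nearly constant on each side.

\paragraph{Step 1: Expansion on each side of the boundary.}
We claim that for every $h:\Omega\to\mathbb R$,
\begin{equation}\label{eq:side}
\min_{c}\sum_{z\in U}\mu(z)(h(z)-c)^2\ \lesssim\ \mathcal G_U(h):=\sum_{\substack{z,z'\in U\\|z-z'|=1}}\mu(z)(h(z)-h(z'))^2 ,
\end{equation}
and that the same holds with $U^c$ in place of $U$.

By \cite[Theorem 1.1]{DM14}, the walk on an increasing set $A\subset\{0,1\}^N$ of density $\alpha$, which flips a uniform coordinate unless this would leave $A$, has conductance at least $\alpha/(16N)$. For $\alpha=1/2$, Cheeger's inequality gives a spectral gap of order at least $N^{-2}$. (The sharp order is $N^{-1}$ \cite{FF25}.) Let $m(s)$ be the average of $h(s,\cdot)$ over $U_s$. Applying this bound in each fibre, we get
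\begin{equation}\label{eq:fibre}
\sum_{(s,\varepsilon)\in U}\mu(s,\varepsilon)\big(h(s,\varepsilon)-m(s)\big)^2\lesssim\mathcal G_U(h).
\end{equation}
If $s$ and $s'$ are neighbours, then $U_s\cap U_{s'}$ has density at least $1/4$ by Harris's inequality. For $\varepsilon$ in this intersection,
\[
\tfrac13(m(s)-m(s'))^2\le(m(s)-h(s,\varepsilon))^2+(h(s,\varepsilon)-h(s',\varepsilon))^2+(h(s',\varepsilon)-m(s'))^2 .
\]
Average over such $\varepsilon$, and sum over neighbouring $s,s'$ with the marginal weight of $s$. The Efron--Stein inequality and \eqref{eq:fibre} then give $\operatorname{Var}_\mu(m)\lesssim\mathcal G_U(h)$. Together with \eqref{eq:fibre}, this proves \eqref{eq:side}. The fibres of $U^c$ are decreasing and have density $1/2$, so the same argument applies to $U^c$.

\paragraph{Step 2: Integrating a form with small circulations.}
Let $\theta$ be an antisymmetric function on ordered pairs of neighbours in $\Omega$. Its \emph{circulation} around a two-dimensional face of $\Omega$ is the sum of its values on the four edges, oriented cyclically. Let $\Gamma(y)$ be the largest absolute value of the circulation around a face containing $y$. We claim that there is a function $h:\Omega\to\mathbb R$ with
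\begin{equation}\label{eq:cone}
\sum_{|z-z'|=1}\mu(z)\big(\theta(z,z')-h(z)+h(z')\big)^2\le L^3\sum_{y\in\Omega}\mu(y)\Gamma(y)^2 .
\end{equation}
This is a weighted $\ell^2$ form of the coboundary expansion of the hypercube, and we use the usual argument of averaging over a base point; see \cite{Gro10,KM19}.

For $o,z\in\Omega$, put $y^k(z)=(o_1,\dots,o_k,z_{k+1},\dots,z_L)$. Let $h_o(z)$ be the sum of $\theta$ along the path $z=y^0(z),y^1(z),\dots,y^L(z)=o$, where a stationary step contributes zero. Suppose that $z$ and $z'$ differ only in coordinate $i$. Their paths run side by side for $i-1$ steps, and merge at step $i$ along the edge joining $y^{i-1}(z)$ to $y^{i-1}(z')$. Hence $\theta(z,z')-h_o(z)+h_o(z')$ is the sum, over $1\le k<i$, of the circulations around
\[
y^{k-1}(z)\to y^{k-1}(z')\to y^k(z')\to y^k(z)\to y^{k-1}(z),
\]
where degenerate faces contribute zero. Its square is at most $L\sum_{k<L}\Gamma(y^k(z))^2$. If $o$ and $z$ are independent with law $\mu$, then each $y^k(z)$ has law $\mu$. So \eqref{eq:cone} holds for $h_o$ on average over $o$, and hence for some $o$.

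\paragraph{Step 3: The form associated with $g$.}
For neighbours $z\in U$ and $z'\notin U$, set $\theta(z,z')=g(z)=-\theta(z',z)$. Set $\theta=0$ on all other edges. A circuit around a face leaves $U$ as often as it enters, and does so at most twice. Its circulation is thus a sum of at most two differences $g(z)-g(z')$, where $z,z'\in\partial U$ lie on the face. It follows that $\sum_y\mu(y)\Gamma(y)^2\lesssim\mathcal D(g)$. By Step 2 there is a function $h$ such that
\begin{equation}\label{eq:potential}
\sum_{|z-z'|=1}\mu(z)\big(\theta(z,z')-h(z)+h(z')\big)^2\lesssim\mathcal D(g).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:fibred}]
The form $\theta$ vanishes on edges inside $U$ and on edges inside $U^c$. So \eqref{eq:potential} gives $\mathcal G_U(h)+\mathcal G_{U^c}(h)\lesssim\mathcal D(g)$. By Step 1 there are constants $c_1,c_2$ with
\[
\sum_{z\in U}\mu(z)(h(z)-c_1)^2+\sum_{z\notin U}\mu(z)(h(z)-c_2)^2\lesssim\mathcal D(g).
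\]
For each $z\in\partial U$ choose a neighbour $z'\notin U$. Then
\[
g(z)-(c_1-c_2)=\big(\theta(z,z')-h(z)+h(z')\big)+(h(z)-c_1)-(h(z')-c_2).
\]
Square this identity and sum it against $\mu(z)$. Each $z'$ is chosen at most $L$ times, so all three contributions are $\lesssim\mathcal D(g)$.
\end{proof}

\section{Polynomial mixing at the self-dual point}\label{sec:proof}

It remains to parametrise $\W$ by independent bits. We first do this for the positions of the burgers and orders, which form a Dyck word, that is, a well-formed sequence of brackets. The construction adapts the use of bracket matching in \cite{BCS16}.

\begin{Lem}[Dyck words from independent bits]\label{lem:dyck}
There is a map $\rho$ from $\{0,1\}^{2n}$ onto the Dyck words of length $2n$ such that every Dyck word has at most $4n^2$ preimages, and changing one bit of $b$ changes at most $9$ letters of $\rho(b)$.
\end{Lem}

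\begin{proof}
Read $b$ as a sequence of brackets and match them in the usual way. The unmatched brackets, $2m$ in number, consist of some closing brackets followed by some opening ones. Overwrite them with $m$ opening brackets followed by $m$ closing ones. The result $\rho(b)$ is a Dyck word, and $\rho$ fixes Dyck words.

No matched pair of $b$ encloses an unmatched bracket. So if $m\ge1$, the overwritten positions consist of one pair of $\rho(b)$ and all the pairs enclosing it. Thus $b$ is determined by $\rho(b)$, this pair, and the number of unmatched closing brackets. This gives at most $1+n(2n+1)\le4n^2$ preimages.

Changing a bit is one deletion and one insertion. By Lemma~\ref{lem:stable} with a single type, the set of unmatched opening brackets changes by at most two elements. Reading backwards gives the same for closing brackets. The set of unmatched positions therefore changes by at most four elements. For a position unmatched in both sequences, consider the number of unmatched positions to its left minus the number to its right. This is an odd integer whose sign decides the new bracket. It changes by at most $4$, so the sign can change only at the positions where it equals $\pm1$ or $\pm3$. Including the changed bit, at most $1+4+4$ letters are affected.
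\end{proof}

We now have all the ingredients for the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Define $p\in(0,1)$ by $2p/(1-p)=\sqrt q$. Let $\Omega$ be the set of triples
\[
z=(b,\xi,\varepsilon)\in\{0,1\}^{2n}\times\{0,1\}^{2n}\times\{0,1\}^{2n+1},\qquad\varepsilon=(\varepsilon_0,\dots,\varepsilon_{2n}).
\]
Under $\mu$ all bits are independent, the $\xi_i$ have mean $p$, and the others are uniform. This is the setting of Section~\ref{sec:boundary}, with $s=(b,\xi)$ and $\beta=\min(p,1-p)$. Note that $L/\beta\lesssim1$.

We associate with $z$ a word $W(z)\in\W$. If the $i$th bracket of $\rho(b)$ is opening, the $i$th letter is $\rh$ when $\varepsilon_i=1$ and $\rc$ when $\varepsilon_i=0$. If the bracket is closing and $\xi_i=1$, the letter is $\rF$. If it is closing and $\xi_i=0$, the letter is $\rC$ when $\varepsilon_i=1$ and $\rH$ when $\varepsilon_i=0$. Put $\kappa=((1-p)/16)^n$. By Lemma~\ref{lem:dyck}, every $W\in\W$ satisfies
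\begin{equation}\label{eq:weights}
\kappa\,q^{\#\rF(W)/2}\le\mu\{z:W(z)=W\}\le4n^2\kappa\,q^{\#\rF(W)/2},
\end{equation}
and for all $z,z'$,
\begin{equation}\label{eq:lip}
\ed(W(z),W(z'))\le18\,|z-z'| .
\end{equation}

The spare bit $\varepsilon_0$ breaks ties in the definition of
\[
U=\{z:d(W(z))>0\}\cup\{z:d(W(z))=0,\ \varepsilon_0=1\}.
\]
Each fibre $U_s$ is increasing by Lemma~\ref{lem:disc}(iii). By Lemma~\ref{lem:disc}(i), complementing all the bits of $\varepsilon$ exchanges $U_s$ with its complement, so $U_s$ has density $1/2$. Theorem~\ref{thm:fibred} therefore applies.

If $z\in\partial U$, then $d(W(z))\ge0$, while $d(W(z'))\le0$ for some neighbour $z'$. By \eqref{eq:lip} and Lemma~\ref{lem:disc}(ii), $W(z)\in\W_0$. Given $f:\X_n\to\mathbb R$, we may thus define $g(z)=f(\Phi(W(z)))$ on $\partial U$. Each $z$ has $O(n^2)$ points within distance two, so \eqref{eq:weights}, \eqref{eq:lip} and Proposition~\ref{prop:compare} yield
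\begin{equation}\label{eq:upper}
\mathcal D(g)\lesssim\kappa\,\En(f).
\end{equation}

In the other direction, use Theorem~\ref{thm:sheffield} to choose, for each $x\in\X_n$, a complete word $W_x$ with $x(W_x)=x$. Every $z$ with $W(z)=W_x$ and $\varepsilon_0=1$ lies in $\partial U$, as one sees by changing $\varepsilon_0$, and satisfies $g(z)=f(x)$. By \eqref{eq:weights} and \eqref{eq:loops}, these points have total mass at least $\kappa w(x)/(2\sqrt q)$. Hence, for every $c$,
\begin{equation}\label{eq:lower}
\sum_{z\in\partial U}\mu(z)(g(z)-c)^2\ge\frac{\kappa}{2\sqrt q}\sum_{x\in\X_n}w(x)(f(x)-c)^2 .
\end{equation}
Combining \eqref{eq:upper} and \eqref{eq:lower} with Theorem~\ref{thm:fibred} proves \eqref{eq:goal}, and so $t_{\rm rel}\lesssim1$.

The chain is lazy and reversible, so $t_{\rm mix}\le\lceil t_{\rm rel}\log(4/\min\pi)\rceil$ by \cite[Chapter 12]{LP17}. There are at most $5^{2n}$ rooted decorated maps with $n$ edges, and $1\le\ell\le n+1$. Hence $\log(4/\min\pi)\lesssim1$, which gives $t_{\rm mix}\lesssim1$.
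\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:SW}]
We follow Ullrich's comparison \cite{Ull14}. Fix a map with labelled half-edges, and let $(\omega,\tau)$ be the Edwards--Sokal coupling of the random-cluster and Potts models on it. Given the spins $\tau$, each edge whose endpoints have equal spins is open with probability $p_0$, independently, and all other edges are closed. A Swendsen--Wang update samples $\tau$ given $\omega$, and then a new $\omega$ given $\tau$. It is reversible and positive semidefinite, with Dirichlet form $\mathbb E[\operatorname{Var}(f\mid\tau)]$. For any edge $e$, conditioning further on the states of all other edges gives
\[
\mathbb E[\operatorname{Var}(f\mid\tau)]\ge p_0(1-p_0)\,\mathbb E\big[\mathbf 1_{\{e\in\omega\}}\,(f(\omega)-f(\omega\setminus\{e\}))^2\big],
\]
since the endpoints of an open edge have equal spins. Averaging over $e$ and over the map controls the terms of $\En(f)/Z$ which come from switches, up to a factor $\lesssim1$. The terms coming from rotations are controlled as before. So \eqref{eq:goal} again gives $t_{\rm rel}\lesssim1$. The transition matrix is an average of positive semidefinite ones, and the bound on $t_{\rm mix}$ follows as above.
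\end{proof}

\begin{Rk}\label{rk:selfdual}
The proof uses no critical exponent and no estimate on the partition function, which is why it does not distinguish $q<4$ from $q>4$. Self-duality enters through the symmetry between the two types, which gives every fibre $U_s$ density $1/2$. Without this symmetry one side of the boundary can be exponentially small, and Step 1 of Section~\ref{sec:boundary} no longer gives a polynomial bound. Whether the flip dynamics mixes in polynomial time away from the self-dual point is not decided here.
\end{Rk}

\end{document}
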